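\documentclass[11pt]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Fb}{\overline{\mathbb F}_q}
\newcommand{\PP}{\mathbb P^3(\mathbb F_q)}

\title[The exponent $7/6$ for the Falconer distance problem]
{The exponent $7/6$ for the Falconer distance problem in two dimensional
vector spaces over arbitrary finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study distances between two subsets $E,F$ of $\F_q^2$, where $q$ is any odd
prime power. We prove that they determine a positive proportion of all distances
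as soon as $|E||F|\ge q^{7/3}$. This improves the condition
$|E||F|\gtrsim q^{8/3}$ of Koh and Shen \cite{KS}, and for a single set it lowers
the best known exponent over general finite fields from $4/3$ to $7/6$. We also
obtain the sharp $L^2$ estimate for the distance counting function. Both results
come from estimates for intersecting lines in three dimensions that do not depend
on the characteristic.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Falconer \cite{Fa} asked whether a compact subset of $\mathbb R^d$ of Hausdorff
dimension greater than $d/2$ must have a distance set of positive measure. In the
plane, Wolff \cite{Wo99} proved this for dimension greater than $4/3$, and a proof
of the whole conjecture has recently been announced in \cite{OA}. The discrete
planar problem of Erd\H{o}s was solved up to a logarithm by Guth and Katz
\cite{GK15}.

The finite field version is due to Iosevich and Rudnev \cite{IR}. Let $q$ be an odd
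prime power and let $Q$ be a nondegenerate quadratic form on $\F_q^d$, the main
example being $x_1^2+\dots+x_d^2$. For $E,F\subset\F_q^d$ put
$$\Delta(E,F)=\{Q(x-y):x\in E,\ y\in F\}.$$
We write $X\lesssim Y$ or $X=O(Y)$ if $X\le CY$ for an absolute constant $C$. For
$d=2$ it is conjectured that $|E|\ge q^{1+\varepsilon}$ implies
$|\Delta(E,E)|\ge c_\varepsilon q$. The exponent $3/2$ was obtained in \cite{IR},
and the exponent $4/3$ by Chapman, Erdo\u{g}an, Hart, Iosevich and Koh
\cite{CEHIK}; see also \cite{BHIPR}. Koh and Shen \cite{KS} proved the
$L^2-L^4$ extension theorem for plane curves without lines, and deduced for
$Q=x_1^2+x_2^2$ that
\begin{equation}\label{old}
|E||F|\gtrsim q^{8/3}\quad\Longrightarrow\quad|\Delta(E,F)|\gtrsim q .
\end{equation}
Their extension theorem is best possible, and it is \eqref{old} that we improve.
For sets of unequal sizes, \eqref{old} was refined by Koh and Sun \cite{KSun}.

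More is known when $q$ is prime. Murphy, Petridis, Pham, Rudnev and Stevens
\cite{MPPRS} reached the exponent $5/4$, even for pinned distances. Building on
work of Lewko \cite{Le}, Pham, Shen, Tran and Xue \cite{PSTX} have now settled the
prime field problem up to logarithmic factors. These arguments use incidence
theorems whose strength is limited by the characteristic. Over general finite
fields the exponent has remained $4/3$ (see \cite{PSX,Zh}), and an example of
Murphy and Petridis \cite{MP19} shows that $4/3$ cannot be lowered if one asks for
\emph{all} distances. Our main theorem is the following.

\begin{theorem}\label{Main}
Let $q$ be an odd prime power and $Q$ a nondegenerate quadratic form on $\F_q^2$.
If $E,F\subset\F_q^2$ and $|E||F|\ge64q^2$, then
$$|\Delta(E,F)|\gtrsim\min\left\{q,\ \left(\frac{|E||F|}{q}\right)^{3/4}\right\}.$$
In particular, $|\Delta(E,F)|\gtrsim q$ whenever $|E||F|\ge q^{7/3}$, and
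$|\Delta(E,E)|\gtrsim q$ whenever $|E|\ge q^{7/6}$.
\end{theorem}

Thus any $8q$ points determine $\gtrsim q^{3/4}$ distances, although the $q$ points
of $\F_{\sqrt q}^2$ determine only $q^{1/2}$ for the standard form.

\begin{corollary}\label{cor}
Let $q$ be an odd prime power.
\begin{enumerate}
\item If $d$ is even, $E\subset\F_q^d$ and $|E|\ge q^{\frac d2+\frac16}$, then
$|\Delta(E,E)|\gtrsim q$.
\item If $A\subset\F_q$ and $|A|\ge q^{7/12}$, then $|(A-A)(A-A)|\gtrsim q$.
\end{enumerate}
\end{corollary}

For general $q$, the previous exponent in (1) was $\frac d2+\frac13$
\cite{Zh,PSX}. In (2) it was $\frac23-\frac1{1689}$, due to Zhi \cite{Zhi}, who
refined the method of Murphy and Petridis \cite{MP18}. That method gives more than
half of $\F_q$, whereas our constant is not specified.

Let $\nu(t)=|\{(x,y)\in E\times E:Q(x-y)=t\}|$. When $E=F$, the proof of
\eqref{old} rests on the bound
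$\sum_{t\ne0}\nu^2(t)\lesssim q^{-1}|E|^4+q|E|^{5/2}$. We obtain its sharp form.

\begin{theorem}\label{energy}
For every odd prime power $q$ and every $E\subset\F_q^2$,
$$\sum_{t\ne0}\nu^2(t)\lesssim q^{-1}|E|^4+q^{3/2}|E|^2 .$$
If $q$ is a square and $Q=x_1^2+x_2^2$, then the reverse inequality holds for
every union $E$ of at least four cosets of $\F_{\sqrt q}^2$.
\end{theorem}

So the second moment of $\nu$ yields the exponent $5/4$ over all fields, and
nothing smaller. To reach $7/6$ we first discard the pairs $(x,y)$ which lie on
rich lines. Equal distances among the other pairs are counted by the next theorem.
Given a set $L$ of $2\times2$ matrices over $\F_q$, call a pair of distinct
matrices $M,M'\in L$ \emph{$c$-sparse} if $\det(M-M')=0$ and the affine line
through $M$ and $M'$ contains at most $c$ elements of $L$.

\begin{theorem}\label{lines}
Let $L\subset M_2(\F_q)$, $c\ge1$ and $N\ge\max\{|L|,c^2q^2\}$. Then the number of
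$c$-sparse pairs in $L$ is $O(q^{-1}N^2+q^{3/4}N^{5/4})$.
\end{theorem}

\begin{remark}
Section \ref{section2} interprets matrices as lines in three dimensions. Theorem
\ref{lines} is proved in Section \ref{section3}, and the distance results in
Section \ref{section4}. Several ideas are borrowed. The passage from distances to
lines is that of Elekes--Sharir \cite{ES} and Guth--Katz \cite{GK15}. Lemma
\ref{det} is a determinant argument in the spirit of Bombieri and Pila \cite{BP};
related $3/2$-moment bounds for lines appear in \cite{EOT,Ko}. Lemma \ref{reduce}
is a version of the degree reduction of \cite{GK10}, which builds on Dvir's method
\cite{Dv}. The last step in the proof of Theorem \ref{lines} is akin to Wolff's
hairbrush argument \cite{Wo95}.
\end{remark}

\begin{remark}
We do not reach the conjectured exponent $1$. For prime $q$ and $E=F$, the exponent
in \cite{PSTX} is better than ours; the point of Theorem \ref{Main} is that it
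holds in every finite field of odd order.
\end{remark}

\section{Notation and definitions for lines in three dimensions}\label{section2}

\subsection{Matrices as lines}
We identify $M\in M_2(\F_q)$ with the line
$$\ell_M=\{[u:Mu]:u\in\F_q^2\setminus\{0\}\}\subset\PP .$$
A \emph{family of lines} is a subset $L$ of $M_2(\F_q)$, and $k(z)$ denotes the
number of lines of $L$ through a point $z$. Distinct lines $\ell_M,\ell_{M'}$ meet
exactly when $\det(M-M')=0$. They then have one common point and span one plane.

The plane $\{[u:w]:\phi\cdot w=\psi\cdot u\}$ contains $\ell_M$ if and only if
$\psi=M^T\phi$, that is, $[\phi:\psi]\in\ell_{M^T}$. Transposition preserves sparse
pairs. Hence each statement below about points has a \emph{dual} statement about
planes.

Suppose that $\ell_M$ and $\ell_{M'}$ meet at $z$ and span $\pi$. The condition
$z\in\ell_{M''}\subset\pi$ prescribes a right and a left null vector of $M''-M$,
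so it says that $M''$ is on the affine line through $M$ and $M'$. Therefore the
pair is $c$-sparse exactly when at most $c$ lines $\ell\in L$ satisfy
$z\in\ell\subset\pi$.

We need a standard eigenvalue bound; compare \cite{Vi}.

\begin{lemma}\label{mix}
Let $W$ be a real function on the planes of $\PP$, and put
$\widetilde W(z)=\sum_{\pi\ni z}W(\pi)$. With
$\delta=\frac{q^2+q+1}{q^3+q^2+q+1}\le\frac1q$, we have
\begin{equation}\label{var3}
\sum_z\Big(\widetilde W(z)-\delta\sum_\pi W(\pi)\Big)^2\le q^2\sum_\pi W(\pi)^2 .
\end{equation}
Consequently, a set $X$ of points and a set $Y$ of planes have at most
$q^{-1}|X||Y|+q\sqrt{|X||Y|}$ incidences.
\end{lemma}

\begin{proof}
The point--plane incidence matrix $B$ has constant row and column sums, and
$B^TB=q^2I+(q+1)J$, where $J$ is the all-ones matrix. Apply this to $W$ minus its
mean to get \eqref{var3}. For the second claim take $W=1_Y$ and use the
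Cauchy--Schwarz inequality.
\end{proof}

\subsection{Affine coordinates and surfaces}
In the chart $u=(1,t)$, the matrix with columns $a,v$ becomes the line
$$\{(t,a+tv):t\in\F_q\}\subset\F_q^3 .$$
We call $t$ the \emph{height} and $v$ the \emph{direction}. Distinct lines through
a point have distinct directions. Interchanging the columns gives the chart
$u=(t,1)$, and the two charts cover every $\ell_M$.

A \emph{surface} is the zero set of a polynomial $f$ in three variables over the
algebraic closure $\Fb$. It \emph{contains} a line if $f(t,a+tv)$ is the zero
polynomial. Let $\mu(z)$ be the order of vanishing of $f$ at $z$. We use three
facts.
\begin{enumerate}
\item[(F1)] (B\'ezout.) Two surfaces of degrees $n,n'$ without a common component
contain at most $nn'$ common lines.
\item[(F2)] If the surface does not contain $\ell$, then
$\sum_{z\in\ell}\mu(z)\le\deg f$.
\item[(F3)] The directions of the lines through $z$ contained in the surface are
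zeros of a nonzero polynomial of degree at most $\mu(z)$.
\end{enumerate}
For (F2), count the roots of $f(t,a+tv)$. For (F3), evaluate at $(1,v)$ the lowest
homogeneous part of the Taylor expansion of $f$ at $z$.

\section{Proof of Theorem \ref{lines}}\label{section3}

\subsection{Key estimates for the proof of Theorem \ref{lines}}
In the first three lemmas, $z$ ranges over $\F_q^3$. For $\kappa\ge1$, we say that
$L$ is \emph{$\kappa$-spread} if there is a height $t_0\in\F_q$ such that
$k(z)\le\kappa$ for every point $z$ of height $t_0$. Put
$$\Phi_\kappa(x)=\min\{x^2/\kappa,\ x^{3/2}\}.$$
The first lemma shows that one good height controls all the others.

\begin{lemma}\label{det}
If $L$ is $\kappa$-spread, then
\begin{equation}\label{det1}
\sum_z\Phi_\kappa(k(z))\lesssim q|L| .
\end{equation}
If moreover all lines of $L$ lie in a surface with multiplicity function $\mu$,
then
\begin{equation}\label{det2}
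\sum_{z:\ k(z)>4\kappa\mu(z)}\frac{k(z)^2}{\mu(z)}\lesssim q|L| .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\xi\in\Fb\setminus\F_q$. The function $\eta(v)=v_1+\xi v_2$ is injective on
$\F_q^2$. Form the matrix over $\Fb[t]$ with one row for each line $(a,v)\in L$
and with entries
$$(a_1+tv_1)^{i_1}(a_2+tv_2)^{i_2}\,\eta(v)^j,\qquad
0\le i_1,i_2\le q-1,\quad 0\le j\le\kappa-1 .$$
At $t=t_0$ it has rank $|L|$. Indeed, the monomials $w_1^{i_1}w_2^{i_2}$ span all
functions on $\F_q^2$, and the powers $\eta^j$ span all functions on the at most
$\kappa$ lines through any point $(t_0,w)$. So some $|L|\times|L|$ minor
$\mathcal D(t)$ is a nonzero polynomial, and $\deg\mathcal D\le2q|L|$.

For $d\ge0$, let $U_d\subset\Fb[v_1,v_2]$ be spanned by the products $\eta^jP$ with
$0\le j\le\kappa-1$ and $\deg P\le d$. Let $h_z(d)$ be the dimension of the
restriction of $U_d$ to the $k(z)$ directions of the lines of $L$ through $z$. We
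claim that
\begin{equation}\label{order}
\sum_z\sum_{d\ge0}\big(k(z)-h_z(d)\big)\le2q|L| .
\end{equation}
Fix $z=(\theta,w)$ and write $t=\theta+\epsilon$. The row of a line through $z$
has entries
$$(w_1+\epsilon v_1)^{i_1}(w_2+\epsilon v_2)^{i_2}\,\eta(v)^j .$$
In each column, the coefficient of $\epsilon^d$ is the value at $v$ of a fixed
element of $U_d$. Let $Z_d$ be the space of vectors $(c_\ell)_{\ell\ni z}$ over
$\Fb$ with $\sum_\ell c_\ell P(v_\ell)=0$ for all $P\in U_d$. Then
$Z_0\supset Z_1\supset\cdots$ and $\dim Z_d=k(z)-h_z(d)$, which is zero for large
$d$. A combination of these rows with coefficient vector in $Z_d$ is divisible by
$\epsilon^{d+1}$.

Choose a basis of $\Fb^{\,k(z)}$ that contains a basis of each $Z_d$, and perform
the corresponding invertible row operation. We can then extract from these rows
the factor $\epsilon$ to the total power $\sum_d\dim Z_d$. Different points of
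height $\theta$ involve disjoint sets of rows. Hence $\mathcal D$ vanishes at
$\theta$ to order at least $\sum_z\sum_d(k(z)-h_z(d))$, where $z$ runs over the
points of height $\theta$. Summing over $\theta\in\F_q$ proves \eqref{order}.

Since $v_1=\eta-\xi v_2$, the space $U_d$ lies in the span of the $\eta^jv_2^b$
with $j\le\kappa-1+d$ and $b\le d$. Thus $h_z(d)\le(d+1)(\kappa+d)$. Suppose that
$k=k(z)>16\kappa$, and put $m=\min\{k/\kappa,\sqrt k\}\ge4$. For the at least $m/8$
values of $d$ with $d+1\le m/4$, we have $h_z(d)\le k/4+k/16\le k/2$. So $z$
contributes at least $km/16=\Phi_\kappa(k)/16$ to \eqref{order}. At the other
points $\Phi_\kappa(k(z))\le16k(z)$, and $\sum_zk(z)=q|L|$. This proves
\eqref{det1}.

Now let $L$ lie in a surface. Elements of $U_d$ have degree at most $\kappa+d-1$.
The polynomials in two variables of degree at most $D$, modulo a nonzero
polynomial of degree at most $\mu$, form a space of dimension at most $\mu(D+1)$.
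By (F3), therefore, $h_z(d)\le\mu(z)(\kappa+d)$. If $k(z)>4\kappa\mu(z)$, this is at
most $k(z)/2$ for $0\le d\le k(z)/(4\mu(z))$. Such a point contributes at least
$k(z)^2/(8\mu(z))$ to \eqref{order}, which gives \eqref{det2}.
\end{proof}

Next we find a good height for half of the lines, provided that they do not
cluster in a surface.

\begin{lemma}\label{reduce}
Let $\kappa\ge1$ and $|L|\le\kappa q^2$. Suppose that, for every $n$, each
irreducible surface of degree $n$ contains at most $\kappa qn$ lines of $L$. Then
$L$ has a $100\kappa$-spread subfamily with at least $|L|/2$ lines.
\end{lemma}

\begin{proof}
Let $L'\subset L$ be nonempty, and call a point \emph{heavy} for $L'$ if it lies on
more than $100\kappa$ lines of $L'$. We claim that some line of $L'$ has at most
$q/2$ heavy points. Suppose not, and put
$D=\lfloor|L'|/(4\kappa q)\rfloor\le q/4$.

Order $L'$ uniformly at random, and call a line \emph{new} if at most $D$ of its
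points lie on earlier lines. Fix $\ell\in L'$ and reveal the lines in order until
$\ell$ appears. Call a step \emph{decisive} if the line revealed is $\ell$, or
passes through a heavy point of $\ell$ which no earlier line contains. If $\ell$ is
new, it appears at one of the first $D+1$ decisive steps. Before each of these
steps at least $q/4$ heavy points of $\ell$ are uncovered, and at least
$99\kappa q/4$ other unrevealed lines pass through them. So $\ell$ is new with
probability at most $4(D+1)/(99\kappa q)$. Since $|L'|<4\kappa q(D+1)$, some
ordering has at most $\frac{16}{99}(D+1)^2<\frac16(D+1)^2$ new lines.

Vanishing identically on a line imposes $D+1$ linear conditions on polynomials of
degree at most $D$, and $\frac16(D+1)^3<\binom{D+3}3$. So a nonzero polynomial of
degree at most $D$ vanishes on all the new lines. Every other line has at least
$D+1$ points on earlier lines, so by induction the polynomial vanishes on all of
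$L'$. Applying the hypothesis to its irreducible factors gives
$|L'|\le\kappa qD\le|L'|/4$. This contradiction proves the claim.

Using the claim, remove the lines of $L$ one at a time, so that each has at most
$q/2$ heavy points for the family present just before its removal. By averaging,
there is a height $t_0$ such that, for at least half of the lines, the point of
height $t_0$ was not heavy at that moment. These lines form a $100\kappa$-spread
family: among those through a given point of height $t_0$, consider the first one
removed.
\end{proof}

Iteration gives estimates for the whole family.

\begin{lemma}\label{moments}
There is an absolute constant $C_0$ for which the following hold.
\begin{enumerate}
\item Under the hypotheses of Lemma \ref{reduce},
$\sum_z\Phi_\kappa(k(z))\lesssim q|L|$.
\item Let $L$ lie in an irreducible surface of degree $n\le q$ with multiplicity
function $\mu$, and suppose that $\kappa:=|L|/(qn)\ge q^{1/4}$. Then
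$$\sum_{z:\ k(z)>C_0\kappa\mu(z)}\frac{k(z)^2}{\mu(z)}\lesssim q|L| .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\kappa_j=\kappa$ in case (1), and $\kappa_j=\max\{1,2^{-j}\kappa\}$ in case
(2). Every subfamily with at most $2^{-j}|L|$ lines satisfies the hypotheses of
Lemma \ref{reduce} with parameter $\kappa_j$. In case (2) this holds because the
subfamily has at most $\kappa_jqn\le\kappa_jq^2$ lines, and by (F1) any other
irreducible surface, of degree $n'$, contains at most $nn'\le qn'$ of them.

Applying Lemma \ref{reduce} repeatedly, we partition $L$ into families $L^j$, with
$0\le j\le4\log_2q$, such that $|L^j|\le2^{-j}|L|$ and $L^j$ is
$100\kappa_j$-spread. Let $k^j(z)$ count the lines of $L^j$ through $z$. Since
$\sum_j(j+1)^{-2}<2$, for every $z$ there is a $j$ with
\begin{equation}\label{pigeon}
k(z)\le2(j+1)^2k^j(z).
\end{equation}
In case (1), \eqref{pigeon} and \eqref{det1} give
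$$\sum_z\Phi_\kappa(k(z))\lesssim\sum_j(j+1)^4\sum_z\Phi_{100\kappa}(k^j(z))
\lesssim\sum_j(j+1)^42^{-j}q|L|\lesssim q|L| .$$
In case (2) we have $(j+1)^2\kappa_j\lesssim\kappa$, because
$(j+1)^2\lesssim q^{1/4}\le\kappa$. So if $C_0$ is large and
$k(z)>C_0\kappa\mu(z)$, the index $j$ in \eqref{pigeon} satisfies
$k^j(z)>400\kappa_j\mu(z)$. The same summation, now with \eqref{det2}, completes
the proof.
\end{proof}

The next lemma makes no assumption about surfaces. It confines most sparse pairs
to a small set of points.

\begin{lemma}\label{key}
Let $K\ge q^{1/4}$ and $|L|\le Kq^2$. Then there is a set $R\subset\PP$ with
\begin{equation}\label{Rsize}
\sum_{z\in R}k(z)\lesssim\frac{q|L|}K,\qquad|R|\lesssim\frac{q|L|}{K^3},
\end{equation}
such that only $O(qK|L|)$ of the $K$-sparse pairs in $L$ meet outside $R$.
\end{lemma}

\begin{proof}
It suffices to obtain the first bound in \eqref{Rsize} and the bound on pairs. We
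may then delete from $R$ the points with $k(z)<K^2$. They carry at most
$K^2\sum_{z\in R}k(z)\lesssim qK|L|$ pairs, and the second bound follows. It also
suffices to work in $\F_q^3$, since we can take the union of the sets obtained in
the two charts.

\smallskip
\emph{Step 1: a decomposition of $L$.}
As long as some irreducible surface contains more than $Kq$ times its degree of
the remaining lines, remove all remaining lines in it. This produces distinct
irreducible surfaces $S_i=\{f_i=0\}$ of degrees $n_i$, for $1\le i\le s$, and a
partition $L=L_0\cup L_1\cup\dots\cup L_s$. For $i\ge1$ the lines of $L_i$ lie in
$S_i$, and
$$\kappa_i:=\frac{|L_i|}{qn_i}>K,\qquad n:=\sum_{i\ge1}n_i\le\frac{|L|}{Kq}\le q .$$
No line of $L_0$ lies in any $S_i$, and $L_0$ satisfies the hypotheses of Lemma
\ref{reduce} with parameter $K$. Let $k_i(z)$ count the lines of $L_i$ through $z$.
Let $\mu_i$ be the multiplicity function of $f_i$, so that $\mu=\sum_i\mu_i$ is that
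of $f=\prod_if_i$.

Call a line \emph{singular} if $f$ and its first partial derivatives all vanish
identically on it. An irreducible polynomial over the perfect field $\Fb$ has a
nonzero partial derivative. Hence, for each $i$, some partial derivative of $f$ is
not divisible by $f_i$. By (F1), $S_i$ contains at most $n_in$ singular lines. In
total there are at most $n^2\le|L|/K$ of them.

Differentiation lowers the order of vanishing by at most one. So (F2), applied to
$f$ or to a partial derivative of $f$ or of $f_i$, shows that a nonsingular line
$\ell$ satisfies
\begin{equation}\label{multsum}
\sum_{z\in\ell:\ \mu(z)\ge2}\mu(z)\le2n,\qquad\text{and}\qquad
\sum_{z\in\ell:\ \mu_i(z)\ge2}\mu_i(z)\le2n_i\quad\text{if }\ell\subset S_i .
\end{equation}
Also, a nonsingular line lies in at most one $S_i$.

For $i\ge1$, call a line of $L_i$ through $z$ \emph{regular at $z$} if
$k_i(z)\le C_0\kappa_i\mu_i(z)$. Write
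$$k(z)=k_0(z)+r(z)+x(z),$$
where $r(z)$ counts the lines regular at $z$, and $x(z)$ counts the other lines of
$L\setminus L_0$ through $z$. By Lemma \ref{moments}(1),
\begin{equation}\label{k0}
\sum_{z:\ k_0(z)\le K^2}k_0(z)^2\lesssim qK|L|,\qquad
\sum_{z:\ k_0(z)>K^2}k_0(z)\lesssim\frac{q|L|}K .
\end{equation}
The Cauchy--Schwarz inequality gives $x(z)^2\le\mu(z)\sum_ik_i(z)^2/\mu_i(z)$, the
sum being over those $i\ge1$ with $k_i(z)>C_0\kappa_i\mu_i(z)$. By Lemma
\ref{moments}(2),
\begin{equation}\label{xbound}
\sum_{z:\ \mu(z)\le K}x(z)^2\lesssim qK|L| .
\end{equation}
If $\ell\not\subset S_i$, then by (F2) at most $C_0\kappa_in_i=C_0|L_i|/q$ lines of
$L_i$ meet $\ell$ at a point where they are regular. Therefore
\begin{equation}\label{cross}
\sum_{i\ge1}\big|\{(\ell,\ell')\in L\times L_i:\ \ell\not\subset S_i,\
\ell'\text{ is regular at a point of }\ell\}\big|
\le\frac{C_0|L|^2}q\lesssim qK|L| .
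\end{equation}
In particular, $\sum_zk_0(z)r(z)\lesssim qK|L|$.

\smallskip
\emph{Step 2: the set $R$.}
Define
$$R=\{z\in\F_q^3:\ \mu(z)>K\ \text{ or }\ k_0(z)>K^2\}.$$
By \eqref{multsum}, a nonsingular line has at most $2q/K$ points with $\mu(z)>K$.
The singular lines have at most $q|L|/K$ incidences altogether. At the other
points of $R$ we have $\mu(z)\le K$ and $k_0(z)>K^2$, so that
$$k(z)\le2k_0(z)+K^{-2}\big(x(z)^2+k_0(z)r(z)\big).$$
Now \eqref{k0}, \eqref{xbound} and \eqref{cross} give
$\sum_{z\in R}k(z)\lesssim q|L|/K$.

\smallskip
\emph{Step 3: the pairs outside $R$.}
Consider the $K$-sparse pairs $\ell,\ell'$ meeting at a point $z\notin R$. Those
for which neither line is regular at $z$ number at most
$\sum_{z\notin R}(k_0(z)+x(z))^2\lesssim qK|L|$. So assume that $\ell'\in L_i$ is
regular at $z$. By \eqref{cross} we may also assume that $\ell\subset S_i$. Three
cases remain.

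Suppose that $\ell$ is singular. Given $i$, there are at most $n_in$ choices of
$\ell$ and $q$ choices of $z$. Since $\mu_i(z)\le K$, there are at most
$C_0\kappa_iK$ choices of $\ell'$. The total is at most
$C_0nK\sum_i|L_i|\lesssim qK|L|$.

Suppose that $\ell$ is nonsingular and $\mu_i(z)\ge2$. Then $\ell$ determines $i$,
and by \eqref{multsum} it has at most $2C_0\kappa_in_i\lesssim qK$ such partners
$\ell'$.

Suppose finally that $\ell$ is nonsingular and $\mu_i(z)=1$. Again $\ell$
determines $i$. By (F3), all lines of $S_i$ through $z$ lie in one plane. If $\ell$
forms a $K$-sparse pair with one of them, then at most $K$ of them belong to $L$.
So $\ell$ has at most $qK$ such partners, and the proof is complete.
\end{proof}

\subsection{Completion of the proof}
We now restate the theorem. The proof applies Lemma \ref{key} to points and to
planes at the same time.

\medskip
\noindent{\bf Theorem \ref{lines}.} {\it Let $L\subset M_2(\F_q)$, $c\ge1$ and
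$N\ge\max\{|L|,c^2q^2\}$. Then the number of $c$-sparse pairs in $L$ is
$O(q^{-1}N^2+q^{3/4}N^{5/4})$.}

\begin{proof}
Put $K=N/q^2+3(N/q)^{1/4}$. Then
\begin{equation}\label{Kprop}
K\ge q^{1/4},\qquad|L|\le N\le Kq^2,\qquad c\le c^2\le N/q^2\le K,\qquad
K^4\ge81N/q .
\end{equation}
Regard the unordered $c$-sparse pairs as the edges of a graph on $L$, and let $e$
be their number. Each edge has a point and a plane. We must show that
$e\lesssim qKN$. Assume that $e\ge C_1qKN$, where $C_1$ is a large absolute
constant. The implied constants below do not depend on $C_1$.

\smallskip
\emph{Step 1: any $q^2$ points or planes are negligible.}
Let $R$ be the set of points given by Lemma \ref{key}, and $R^*$ the set of planes
given by its dual. Delete the $O(qKN)$ edges whose point is not in $R$ or whose
plane is not in $R^*$.

Let $Y$ be a set of at most $q^2$ planes. By Lemma \ref{mix}, $R$ and $Y$ have at
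most $q|R|+q^2|R|^{1/2}\lesssim q|R|+q^3$ incidences. An incident point and plane
carry at most $c^2$ edges. By \eqref{Rsize} and \eqref{Kprop}, the number of
remaining edges with plane in $Y$ is therefore
\begin{equation}\label{negl}
\lesssim\frac N{q^2}\left(\frac{q^2N}{K^3}+q^3\right)
=\frac{N^2}{K^3}+qN\lesssim qKN .
\end{equation}
Dually, any set of at most $q^2$ points carries $O(qKN)$ of the remaining edges.

\smallskip
\emph{Step 2: pruning.}
At most $q^2$ planes carry more than $e/q^2$ edges. Delete their edges, which
number $O(qKN)$ by \eqref{negl}. In the current graph, let $d(\ell)$ be the degree
of $\ell$, and let $d(\ell,z)$ and $d(\ell,\pi)$ count the edges at $\ell$ with
point $z$ and with plane $\pi$, respectively. As long as one of the conditions
$$0<d(\ell,z)<K^2,\qquad0<d(\ell,\pi)<K^2,\qquad0<d(\ell)<\frac e{4N}$$
holds, delete the edges counted by that quantity.

Each quantity causes at most one deletion. By \eqref{Rsize} and its dual, only
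$O(qN/K)$ quantities of the first two kinds are ever nonzero. So this process
removes at most $O(qKN)+e/4$ edges, and at least $e/2$ edges survive. From now on
$d$ refers to the final graph, in which none of the three conditions holds.

\smallskip
\emph{Step 3: good points.}
Put $W(\pi)=\sum_\ell d(\ell,\pi)$, which is twice the number of edges with plane
$\pi$. Then $\sum_\pi W(\pi)\le2e$ and $W(\pi)\le2e/q^2$. Hence the right side of
\eqref{var3} is at most $4e^2$, and at most $q^2$ points have
$\widetilde W(z)>4e/q$. Call $z$ \emph{good} if it carries a surviving edge and
$\widetilde W(z)\le4e/q$. By Step 1, the good points carry at least $e/4$ surviving
edges.

Put $T(z)=\sum_{\ell\ni z}d(\ell)$. An edge $\{\ell,\ell'\}$ at $z$ contributes at
least $d(\ell)d(\ell')$ to $T(z)^2$, so
\begin{equation}\label{lower}
\sum_{z\text{ good}}T(z)^2\ge\frac e4\left(\frac e{4N}\right)^2 .
\end{equation}
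Moreover, at least $K^2$ lines of positive degree pass through each good point.
By \eqref{Kprop},
\begin{equation}\label{Tbig}
T(z)\ge\frac{K^2e}{4N}\ge\frac{8e}{qK^2}\qquad\text{for good }z .
\end{equation}

\smallskip
\emph{Step 4: the upper bound.}
Let $z$ be good, and put $W_z(\pi)=\sum_{\ell\ni z}d(\ell,\pi)$. Then
$T(z)=\sum_{\pi\ni z}W_z(\pi)$. In what follows we sum only over planes with
$W(\pi)>0$. The Cauchy--Schwarz inequality gives
$$T(z)^2\le\widetilde W(z)\sum_\pi\frac{W_z(\pi)^2}{W(\pi)}
\le\frac{4e}q\big(\mathrm I(z)+\mathrm{II}(z)\big),$$
where
$$\mathrm I(z)=\sum_\pi\sum_{\ell\ni z}\frac{d(\ell,\pi)^2}{W(\pi)},\qquad
\mathrm{II}(z)=\sum_\pi\sum_{\substack{\ell,\ell'\ni z\\ \ell\ne\ell'}}
\frac{d(\ell,\pi)\,d(\ell',\pi)}{W(\pi)} .$$
Each of the $d(\ell,\pi)$ neighbours $\ell'$ of $\ell$ in $\pi$ has
$d(\ell',\pi)\ge K^2$. Thus $W(\pi)\ge K^2d(\ell,\pi)$, and so
$\mathrm I(z)\le T(z)/K^2$. By \eqref{Tbig}, $\frac{4e}q\mathrm I(z)\le\frac12T(z)^2$.
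It follows that $T(z)^2\le\frac{8e}q\mathrm{II}(z)$.

Two distinct lines have at most one common point, so
$\sum_z\mathrm{II}(z)\le\sum_\pi W(\pi)\le2e$. Therefore
$$\sum_{z\text{ good}}T(z)^2\le\frac{16e^2}q .$$
Comparison with \eqref{lower} gives $e\le1024N^2/q\le1024\,qKN$. For large $C_1$
this contradicts our assumption, and Theorem \ref{lines} is proved.
\end{proof}

\section{Distances determined by two sets}\label{section4}

\subsection{Key estimates for the proof of Theorem \ref{Main}}
Write $Q(x)=x\cdot Ax$ with $A$ symmetric and invertible, and put
$(b_1,b_2)^\perp=(-b_2,b_1)$. For $x,y\in\F_q^2$, let $M(x,y)$ be the matrix with
columns $x-y$ and $(A(x+y))^\perp$. Since $q$ is odd, $M$ is a linear bijection from
$\F_q^2\times\F_q^2$ onto $M_2(\F_q)$, and
\begin{equation}\label{detQ}
\det M(x,y)=(x-y)\cdot A(x+y)=Q(x)-Q(y).
\end{equation}

Let $\lambda$ range over the $q^2+q$ affine lines of $\F_q^2$. We have
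$\sum_\lambda|E\cap\lambda|=(q+1)|E|$ and $\sum_\lambda|E\cap\lambda|^2=|E|^2+q|E|$.
These identities give the well-known estimate
\begin{equation}\label{var2}
\sum_\lambda\left(|E\cap\lambda|-\frac{|E|}q\right)^2\le q|E| ,
\end{equation}
and hence
\begin{equation}\label{rich}
\sum_{\lambda:\ |E\cap\lambda|>b}|E\cap\lambda|^2\le4q|E|\qquad
\text{whenever }b\ge2|E|/q .
\end{equation}

\begin{lemma}\label{poor}
Let $|E|\le|F|$ and $|E||F|\ge64q^2$, and put $b=2\sqrt{|E||F|}/q$. Let $G$ be the
set of pairs $(x,y)\in E\times F$ such that $x\ne y$ and the line through $x$ and
$y$ contains at most $b$ points of $E$. Then $|G|\ge|E||F|/4$.
\end{lemma}

\begin{proof}
Note that $b\ge2|E|/q$. Write $|F\cap\lambda|=|F|/q+(|F\cap\lambda|-|F|/q)$. By
\eqref{rich} for $E$, \eqref{var2} for $F$ and the Cauchy--Schwarz inequality,
$$\sum_{\lambda:\ |E\cap\lambda|>b}|E\cap\lambda||F\cap\lambda|
\le\frac{|F|}q\cdot\frac{4q|E|}b+\sqrt{4q|E|\cdot q|F|}
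=4q\sqrt{|E||F|}\le\frac{|E||F|}2 .$$
Since $|F|\ge8q$, at most $|E|\le|E||F|/4$ pairs have $x=y$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
By symmetry assume that $|E|\le|F|$, and take $b$ and $G$ from Lemma \ref{poor}.
Define
$$\nu_G(t)=|\{(x,y)\in G:Q(x-y)=t\}|,\qquad
L=M\big((E\times F)\cup(F\times E)\big).$$
Suppose that $(x,y),(x',y')\in G$ and $Q(x-y)=Q(x'-y')$. The matrices $M(x,y')$ and
$M(y,x')$ belong to $L$. Their difference $M(x-y,y'-x')$ is nonzero, and it has
determinant zero by \eqref{detQ}. The affine line through them consists of the
matrices
$$M\big(x+s(y-x),\ y'+s(x'-y')\big),\qquad s\in\F_q .$$
If such a matrix is in $L$, then $x+s(y-x)\in E$ or $y'+s(x'-y')\in E$. By the
definition of $G$, each alternative holds for at most $b$ values of $s$. So the
two matrices form a $2b$-sparse pair. As an ordered pair they determine
$x,y,x',y'$.

Apply Theorem \ref{lines} with $c=2b$ and $N=c^2q^2=16|E||F|\ge|L|$. We obtain
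$$\sum_{t\in\F_q}\nu_G^2(t)\lesssim q^{-1}(|E||F|)^2+q^{3/4}(|E||F|)^{5/4}.$$
By the Cauchy--Schwarz inequality and Lemma \ref{poor},
$$|\Delta(E,F)|\ge\frac{|G|^2}{\sum_t\nu_G^2(t)}
\gtrsim\min\left\{q,\ \left(\frac{|E||F|}q\right)^{3/4}\right\}.$$
Finally let $|E||F|\ge q^{7/3}$. Either $|E||F|\ge64q^2$ and this bound applies, or
$q$ is bounded and the conclusion is trivial. \qed

\subsection{Proof of Corollary \ref{cor}}
We use the extraction theorem of Pham, Shen and Xue \cite[Theorem 1.1]{PSX}. For a
nondegenerate form $Q$ on $\F_q^{2m}$ and a set $E\subset\F_q^{2m}$, it provides a
nondegenerate binary form $P$ and a set $E'\subset\F_q^2$ such that
$$|E'|\gtrsim\min\{|E|/q^{m-1},\ q^2\},\qquad
\{P(x-y):x,y\in E'\}\subset\Delta(E,E).$$
If $|E|\ge q^{m+1/6}$, then $|E'|\gtrsim q^{7/6}$. For large $q$, part (1) follows
from Theorem \ref{Main}, and for bounded $q$ it is trivial. For part (2), apply
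Theorem \ref{Main} with $Q(x)=x_1x_2$ and $E=F=A\times A$. \qed

\subsection{Proof of Theorem \ref{energy}}
Let $L=M(E\times E)$ and $K=q^{1/2}+|E|^2/q^2$. Then $|L|\le Kq^2$, $K\ge2|E|/q$ and
$q^2/K\le qK$. We must show that there are $O(qK|E|^2)$ quadruples in $E^4$ with
$Q(x-y)=Q(x'-y')\ne0$. Such a quadruple corresponds to the intersecting lines
$M(x,x')$ and $M(y,y')$. Let $\lambda$ be the line through $x,y$, and $\lambda'$ the
line through $x',y'$.

If the pair is not $K$-sparse, then $m=|E\cap\lambda|$ and $m'=|E\cap\lambda'|$ both
exceed $K$. Given $\lambda$ and $\lambda'$, any three of the four points leave at
most two choices for the fourth, because the distance is nonzero. So $\lambda$ and
$\lambda'$ account for at most $2mm'\min\{m,m'\}\le2(mm')^{3/2}$ quadruples. By
\eqref{rich}, the total in this case is at most
$$2\Big(\sum_{\lambda:\ |E\cap\lambda|>K}|E\cap\lambda|^{3/2}\Big)^2
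\le\frac{32q^2|E|^2}K\lesssim qK|E|^2 .$$

Now consider the graph of $K$-sparse pairs, and let $L'\subset L$ be nonempty. An
edge inside $L'$ is also $K$-sparse with respect to $L'$. Apply Lemma \ref{key} and
its dual to $L'$, obtaining $R$ and $R^*$. By Markov's inequality, some
$\ell\in L'$ has all of the following properties: it contains $O(q/K)$ points of
$R$, it lies in $O(q/K)$ planes of $R^*$, and it has $O(qK)$ edges in $L'$ whose
point is outside $R$ or whose plane is outside $R^*$. A given point and plane carry
at most $K$ edges at $\ell$. Hence the degree of $\ell$ in $L'$ is
$$\lesssim qK+K(q/K)^2\lesssim qK .$$
Removing such lines one at a time, we find that the graph has $O(qK|L|)$ edges.
This proves the upper bound.

For the reverse inequality, let $E$ be a union of at least four cosets of
$\F_{\sqrt q}^2$. Every nonzero $t\in\F_{\sqrt q}$ equals $x_1^2+x_2^2$ for at least
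$\sqrt q-1$ vectors $x\in\F_{\sqrt q}^2$. Thus $\nu(t)\ge(\sqrt q-1)|E|$ for these
$t$, and $\sum_{t\ne0}\nu^2(t)\gtrsim q^{3/2}|E|^2$. Also, each point is at distance
zero from at most $2q\le|E|/2$ points, so $\sum_{t\ne0}\nu(t)\ge|E|^2/2$. The
Cauchy--Schwarz inequality then gives $\sum_{t\ne0}\nu^2(t)\gtrsim q^{-1}|E|^4$.
\qed

\end{document}
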